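# Voronoi Diagrams from Spanning Trees in Deterministic Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar Voronoi diagram with disk-shaped cells can be computed in deterministic linear time from a spanning tree of its dual graph. The algorithm accesses the geometry only through diagrams of constantly many sites. This resolves the open problem of finding deterministic linear-time algorithms for the farthest-segment Voronoi diagram, and for site deletion, order-$k$ refinement and the farthest diagram in abstract Voronoi diagrams. It also computes a three-dimensional convex hull in linear time from an embedded spanning tree of its edge graph, where the previous bound was $O(n\log^* n)$ expected time.

## 1. Introduction

Aggarwal, Guibas, Saxe and Shor [1] computed the Voronoi diagram of the vertices of a convex polygon in deterministic linear time. For point sites, their method also deletes a site, refines an order-$k$ face, and computes the farthest diagram from the convex hull, each in linear time. Which other Voronoi diagrams can be computed in linear time, and from what information?

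**Previous results.** Deterministic linear-time algorithms are known for the medial axis [8] and the constrained Delaunay triangulation [9] of a simple polygon. The latter recovers the Euclidean Delaunay triangulation of a point set from a plane spanning tree. Both use Euclidean geometry and Chazelle's triangulation algorithm [6]. For Klein's abstract Voronoi diagrams [17], such algorithms are known when a given curve visits each region exactly once [18], and under related conditions [3].

That condition already fails for segments and circles, where one site can own many faces. Khramtcova and Papadopoulou [16] overcame this with randomization for the farthest-segment diagram. Junginger and Papadopoulou [15] did so for abstract diagrams. The deterministic problems are left open in [14, 15, 16, 22].

Devillers [11] showed how to use a spanning tree of the Delaunay graph to obtain $O(n\log^* n)$ expected time; see [4] for a recent extension. Chazelle and Mulzer [7] obtain the same expected bound for the hull of a connected set of vertices of a polytope.

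**New results.** We show that a spanning tree always suffices. The setting is a *Voronoi system*, defined in Section 2. It includes abstract Voronoi diagrams and three-dimensional polytopes in general position.

**Theorem 1.** *Suppose we are given a Voronoi system with $n$ sites, together with:*

- *a spanning tree $T$ of its Delaunay graph;*
- *for each edge of $T$, an interior point of the dual Voronoi edge, called its anchor;*
- *the cyclic order of the edges of $T$ around each site.*

*Then the Voronoi diagram can be computed deterministically in $O(n)$ time.*

*Without the cyclic orders, the time is $O(n+\sum_p d_p\log d_p)$, where $d_p$ is the degree of $p$ in $T$. If the system is simple, the anchors need not be given.*

**Theorem 2.** *Each of the following can be computed in deterministic time linear in the size of the stated input.*

| | Output | Input | Previous bound |
|---|---|---|---|
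| (a) | Update of an abstract Voronoi diagram after deleting a site | Boundary of its region | Expected linear [15] |
| (b) | Order-$(k+1)$ subdivision of an order-$k$ abstract Voronoi face | Boundary of the face | Expected linear [15] |
| (c) | Farthest abstract Voronoi diagram | Its faces at infinity, in order | Expected linear [15] |
| (d) | Farthest Voronoi diagram of segments, which may cross | Its faces at infinity, in order | Expected linear [16] |
| (e) | Convex hull of points in convex position in $\mathbb R^3$ | A spanning tree of the edge graph, of bounded degree or with its cyclic orders | Expected $O(n\log^* n)$ [7, 11] |

Section 7 states the general-position assumptions. To my knowledge, no linear bound was known for Theorem 1 or for (e), even with randomization.

**Method.** We divide $T$ into a hierarchy of clusters. Going up, we give each cluster of size $B$ an implicit representation of its diagram. It is built from the children's representations in $B^{2/3+o(1)}$ time and answers queries within the same bound. Going down, we use these queries to refine a coarse version of the final diagram.

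The two phases, and the use of planar separators for sublinear queries, come from Chazelle's triangulation algorithm [6]; see also [2] and the recent simplification [10]. Confining conflicts by separators appears in [5], and binary search for Voronoi vertices on trees appears in [13]. The main new difficulty is that abstract sites offer no coordinates, rays or point location. Section 5.2 replaces these tools by the connectivity of the clusters.

The only nontrivial algorithm used as a subroutine is the following form of the separator theorem [12, 21]. *In a planar graph with at most $K$ vertices, one can find in polynomial time $O(K^{2/3})$ vertices whose removal leaves components of at most $K^{2/3}$ vertices.*

## 2. Voronoi systems

Let $S$ be a finite set of sites with a distinguished site $\omega$, the *frame*. Each site $p$ has a continuous function $f_p$ on the sphere. Every set $R\subseteq S$ whose diagram we form contains $\omega$ and at least one other site. For $p\in R$, put
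$$\mathrm{cell}(p,R)=\{x: f_p(x)\le f_q(x)\text{ for all }q\in R\}.$$

We call $S$ a **Voronoi system** if, for every such $R$, the cells are closed disks and form the faces of a plane 3-regular multigraph $V(R)$, one face per site. For $|R|=2$, we instead require $V(R)$ to be one closed curve.

The dual of $V(S)$ is the *Delaunay graph*. The system is **simple** if no two cells of any $V(R)$ share more than one edge.

The bisector $J(a,b)$ is the common boundary of the cells of $a$ and $b$ in $V(\{a,b,\omega\})$. A site $q$ **kills** a point $x\in J(a,b)$ if $f_q(x)<f_a(x)$. The point is **alive in $R$** if no site of $R$ kills it.

A *named point* is an anchor, or a vertex of some $V(\{p,q,r,\omega\})$. We assume the following operations take constant time when $|R|=O(1)$.

- **(P1)** Construct $V(R)$.
- **(P2)** Given a named point $x\in J(a,b)$ with $a,b\in R$, return a site of $R$ that kills $x$, or the $ab$-edge of $V(R)$ that contains $x$.
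- **(P3)** Find the cyclic order of $O(1)$ named points on the boundary of a cell of $V(R)$.

The functions $f_p$ are never evaluated. We use three elementary facts.

**Fact 1.** If $R\subseteq R'$, then points lying on both $\partial\,\mathrm{cell}(p,R)$ and $\partial\,\mathrm{cell}(p,R')$ have the same cyclic order on the two curves.

This holds for any two nested closed disks.

**Fact 2.** Let $p\in R\subseteq R'$. If every edge along an arc of $\partial\,\mathrm{cell}(p,R')$ separates $p$ from a site of $R$, then this arc is also an arc of $\partial\,\mathrm{cell}(p,R)$, with the same orientation.

Indeed, each point of the arc still has $p$ and a second site of $R$ as nearest sites.

**Fact 3.** If $p\in R$, $x\notin\mathrm{cell}(p,R)$ and $f_p(x)<f_\omega(x)$, then some neighbor $q$ of $p$ in $V(R)$ has $f_q(x)<f_p(x)$.

By Fact 2, the cell of $p$ is unchanged if we keep only $p$, its neighbors and $\omega$.

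**Combining edges.** Suppose $e_1$ and $e_2$ are the $ab$-edges containing $x$ in $V(R_1)$ and $V(R_2)$. We can find the corresponding edge $e$ of $V(R_1\cup R_2)$ in constant time.

Apply (P2) to $a,b,\omega$ and the third sites at the ends of $e_1,e_2$. The resulting edge contains $e$. It cannot run past an end of $e_1$ or $e_2$, because three of the chosen sites tie there. It is therefore alive in $R_1\cup R_2$ and equals $e$.

**Locating a point.** Let $a,b\in D$, and let $x\in J(a,b)$ be named. Suppose we have a cyclically sorted list of named points, called *marks*, on $\partial\,\mathrm{cell}(a,D)$. The *sites of a mark* are its nearest sites in $D$.

Run a binary search among the marks. At each probe, test whether a site of the mark kills $x$, and use (P3) if none does. In logarithmic time this finds either a killer of $x$, or two consecutive marks that *flank* $x$ and whose sites do not kill it.

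By Fact 1, these marks flank $x$ on $\partial\,\mathrm{cell}(a,R)$ whenever $R\subseteq D$ contains $a$, $b$ and their sites, and $x$ is alive in $R$. With fewer than two marks, the flanked arc is the whole boundary.

## 3. Clusters and cut diagrams

The *tour* of a plane tree walks around it and traverses each edge twice. These traversals are its **darts**. Between two consecutive darts lies a **corner** at a site. Root $T$ at $\omega$ and number its darts in tour order.

Put
$$K_i=2^{i+4},\qquad B_0=1,\qquad B_{i+1}=K_iB_i.$$
Then $B_i\ge 2^{i^2/2}$ and $\log B_{i+1}=O(K_i^{2/3})$.

**Lemma 3.** *In $O(n)$ time we can construct nested partitions of the edges of $T$ into subtrees, called clusters, at levels $0,\dots,L$, with these properties.*

1. *Level $0$ consists of single edges, and level $L$ consists of $T$.*
2. *A cluster of level $i+1$ has at most $K_i$ children, and hence at most $B_{i+1}$ edges.*
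3. *The number $m_i$ of clusters of level $i<L$ satisfies $m_i\le 7^i n/B_i$ and $m_{i+1}\le m_i/2$.*
4. *The darts of a cluster form at most three intervals of the tour of $T$.*
5. *The edges of a cluster are consecutive around each site. At most three of its sites have edges outside it.*

*Proof.* Form the first-child/next-sibling binary tree whose nodes are the edges of $T$. A connected set of its nodes is a subtree of $T$. The edges at one site form a path in it. The darts of a node and all its descendants form one interval of the tour. So properties 4 and 5 hold for every connected set of nodes with at most two links leaving it downwards.

A binary tree with $m>K$ nodes can be partitioned as follows. Working bottom-up, mark a node when its remaining subtree has at least $K$ nodes, and cut that subtree off. Then close the marked set under lowest common ancestors. This gives at most $2m/K$ marked nodes.

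Take as parts the single marked nodes and the components of unmarked nodes. Each component has fewer than $K$ nodes and at most one downward link. There are at most $6m/K+1\le 7m/K$ parts, and contracting them gives a binary tree again. If $m\le K$, use one part.

Repeat with $K=K_0,K_1,\dots$. Each round takes $O(m_i)$ time. ∎

We store the intervals of each cluster and the ranges of its edges at the three exceptional sites. This gives constant-time membership tests and indexed access to its darts and to its anchors around any site.

**Adding the frame.** For a cluster $C$, let $S_C$ consist of its sites and $\omega$. If $C$ contains $\omega$, put $\hat C=C$. Otherwise we obtain $\hat C$ by attaching $\omega$ with one *frame edge*, chosen as follows.

Fix an edge $\omega o$ of $T$ once and for all. If $o$ is a site of $C$, use this edge and its anchor. If not, take the edge of $V(S_C\cup\{o\})$ that contains this anchor. One of its ends is a vertex with sites $\omega,o,q$, where $q$ is in $C$. This point is interior to an $\omega q$-edge of $V(S_C)$, and we use it as the anchor of the frame edge $\omega q$.

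In every case, $\hat C$ is an anchored spanning tree of the dual of $V(S_C)$.

**The cut diagram.** Cut $V(S_C)$ at the anchors of $\hat C$, so that each anchor becomes two leaves. By planar tree–cotree duality, the result is a plane tree $G(C)$.

Its leaves correspond, in order, to the darts of $\hat C$. We identify a corner with the path between the two corresponding leaves. This path is the arc of a cell boundary between two consecutive anchors.

Each edge of $G(C)$ lies on two corners, and each internal vertex lies on three. We can find the corners of a given vertex by locating it among the anchors at each of its sites. A vertex is the median of three leaves exactly when its three corners separate them in the tour.

Each cluster will support two queries.

- **Edge$_C(a,b,x)$.** Given any sites $a,b\in S$ and a named point $x\in J(a,b)$, report that $S_C$ kills $x$, or return the $ab$-edge of $V(S_C\cup\{a,b\})$ containing $x$.
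- **Median$_C(\ell_1,\ell_2,\ell_3)$.** Return the median of three distinct leaves of $G(C)$, with its corners.

Clusters with one edge answer both queries in constant time.

## 4. Skeletons

In this section, the edges of a cluster $C$ are partitioned into clusters, called *parts*, of at most $B$ edges each. We will use two cases: the children of $C$, and all clusters of one level when $C=T$.

Declare the following darts of $\hat C$ **special**:

- the first and last dart of each interval of each part;
- the darts of the frame edge of $\hat C$, and their neighbors in the tour of $\hat C$;
- for each part $A$, the darts of $A$ next to a frame dart in the tour of $\hat A$.

This is $O(1)$ darts per part. Further darts may also be declared special. The remaining darts are **ordinary**. An ordinary dart of $A$ has the same predecessor and successor in the tours of $\hat C$ and $\hat A$, and both are darts of $A$.

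The special darts divide the corners of $\hat C$ into **sides**. A side $X$ is *long* if it contains an ordinary dart. In that case all its darts, including the two special darts bounding it, belong to one part $A(X)$. A short side is a single corner, and we choose any part $A(X)$ with its site in $S_{A(X)}$. In both cases, the sites of $X$ lie in $S_{A(X)}$.

The **skeleton** is the subtree of $G(C)$ spanned by the special leaves. The following properties hold because $G(C)$ is a plane tree with internal degree three.

- The **branch vertices** of the skeleton are the vertices whose corners lie in three different sides. Their corners determine the skeleton, with its paths contracted, as a plane tree.
- Removing the branch vertices cuts $G(C)$ into **ladders**. A ladder is a skeleton path between two sides $X,Y$, with subtrees hanging from it. All its edges lie on corners of $X\cup Y$. Two sides share at most one ladder.
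- The hanging subtrees are **twigs**. The leaves of a twig are consecutive ordinary darts of one side $X$, and all its edges lie on corners of $X$.
- The skeleton vertex from which a twig hangs is the **foot** of its leaves. It has two corners in $X$ and one in the opposite side $Y$.
- The ordinary darts of one side in one ladder form an interval, called a **run**. A corner between two darts of a run lies entirely in that ladder.

The numbers of sides, branch vertices, ladders and runs are linear in the number of special darts.

Twigs are inherited from the parts. Let $Z$ be a twig on side $X$, and let $A=A(X)$. All nearest sites of points of $Z$ are sites of $A$, so $Z$ occurs unchanged in $V(S_A)$. If $\hat A$ has a frame edge, its anchor is not on $Z$, since then $Z$ does not touch the cell of $\omega$. Thus $Z$ is also a subtree of $G(A)$, attached to the rest by a single edge.

**Lemma 4 (finding a foot).** *Let $\ell$ be an ordinary dart of a side $X$, let $Z$ be its twig, and let $A=A(X)$. Suppose we know:*

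- *an interval $I$ of ordinary darts of $X$ that contains the leaves of $Z$;*
- *$t$ parts, including $A$, whose site sets have a union $R$ containing the sites of the foot of $\ell$, and both sites of every edge on a corner between two darts of $I$.*

*Then the foot of $\ell$ can be found with $O(t\log(B+1))$ queries to these parts and as much additional time.*

*Proof.* Fix a special dart $\ell_0$ of $A$. For a vertex $v$ on the path from $\ell$ to $\ell_0$ in $G(A)$, let $\mathrm{span}(v)$ be the interval of leaves that $v$ separates from $\ell_0$. It can be read from the corners of $v$. We claim that
$$v\in Z\iff \mathrm{span}(v)\subseteq I\ \text{ and } v \text{ is alive in }R.\tag{1}$$

The forward implication holds because $Z$ is a subtree of both $G(A)$ and $G(C)$.

For the converse, consider the middle corner of $v$, which lies between two darts of its span. Let $p$ be its site. Since $v$ is alive in $R$, Fact 1 places it on the arc of $\partial\,\mathrm{cell}(p,R)$ between the anchors of these two darts. By Fact 2 and the hypothesis on $R$, that arc is the corresponding corner of $G(C)$. So $v$ is a vertex of $G(C)$.

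Each corner of $v$ in $G(A)$ is next to an ordinary dart, so it is bounded by the same darts in $G(C)$. By Fact 1, $v$ has the same three corners in both trees. Two of its branches in $G(C)$ therefore contain only ordinary leaves, and one of them contains $\ell$. Hence $v\in Z$, proving (1).

The vertices of $Z$ form a prefix of the path from $\ell$ to $\ell_0$. Every internal vertex of this path is Median$_A(\ell,\ell_0,\ell')$ for some leaf $\ell'$. This median moves monotonically as $\ell'$ runs through either tour interval between $\ell$ and $\ell_0$. Two binary searches using (1) thus find the last vertex of $Z$ on the path: of their two results, take the one with the larger span. Each test uses $t$ Edge queries.

The edge leaving this vertex towards the foot separates the sites of its two outer corners. Find this edge in $V(R)$ by combining $t$ Edge queries. It ends at the foot, because the sites of the foot are in $R$. If $Z$ has no internal vertex, start from the anchor of $\ell$ instead. ∎

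We use Lemma 4 in two ways.

- **Globally:** $I$ consists of all ordinary darts of $X$, and we use all parts, so that $R=S_C$.
- **Locally:** $I$ is the run of $\ell$, and we use only $A(X)$ and $A(Y)$, where $Y$ is the opposite side.

In the local case, we find the corners of the foot in $O(\log(B+1))$ time by locating it among the anchors of $A(X)$ and $A(Y)$. A short side needs no search.

**Lemma 5.** *The median of three leaves of $G(C)$ is a branch vertex, the foot of one of the leaves, or a vertex of a twig containing at least two of them. In the last case it is found by one Median query to the twig's part.*

*Proof.* If no twig contains two of the leaves, the median is on the skeleton. If it is not a branch vertex, one of its three branches is a twig, and this twig contains one of the leaves.

Otherwise a twig $Z$ of a part $A$ contains two or three of the leaves. Replace a leaf outside $Z$, if there is one, by a special dart of $A$. The median in $G(A)$ is then the required vertex. ∎

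## 5. The data structure

Let $C$ be a cluster of level $i+1$ with at least two edges. Its parts are its children. Write $K=K_i$ and $B=B_{i+1}$.

**Proposition 6.** *A structure for $C$ can be built with $K^{O(1)}$ queries to its children and $K^{O(1)}$ additional time. It answers Edge and Median queries with $O(K^{2/3})$ queries to the children and $K^{O(1)}$ additional time.*

### 5.1 Construction and median queries

During construction, we answer Edge queries for $C$ by asking every child and combining the answers. This gives the frame anchor, which we locate among the anchors at its site. We then list the $O(K)$ special darts and sides.

The global form of Lemma 4 gives the foot, and hence the opposite side, of any ordinary dart. The darts of a side with a given opposite side form an interval. So we find all runs by binary search, using $O(K\log B)$ applications of the lemma.

A corner of a branch vertex cannot lie between two darts of one run. Its site is therefore an endpoint of a special dart, or of the first or last dart of a run. There are $O(K)$ such sites. We list the vertices defined by all triples of them, and keep those that are alive in $S_C$ and have corners in three different sides. These are the branch vertices. We store the resulting skeleton.

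For a Median query, compute the feet of the ordinary query leaves by the local form of Lemma 4. Two leaves share a twig exactly when they share a foot. Now apply Lemma 5, checking candidate vertices by their corners. This uses $O(\log B)=O(K^{2/3})$ queries to children.

To prepare for Edge queries, form the *child graph*. It joins distinct children $A(X)$ and $A(Y)$ whenever $X$ and $Y$ are long sides that share a ladder.

**Lemma 7.** *The child graph is planar.*

*Proof.* For each such pair, choose an edge of the ladder's skeleton path. It is not half of an anchored edge, since its two corners would then be next to one dart belonging to both children. So its dual is a Delaunay edge outside $\hat C$. This dual edge leaves one endpoint between two consecutive darts of $A(X)$, and the other between two consecutive darts of $A(Y)$.

These dual edges and $C$ form a plane graph. Around each site, the edges of one child and the chosen dual edges between them are consecutive. We can therefore split each site into one vertex per child while preserving planarity. The children become disjoint connected subgraphs, and contracting them gives the child graph. ∎

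Choose a set $\Sigma$ of $O(K^{2/3})$ children whose removal leaves components of at most $K^{2/3}$ children.

Let $W$ consist of $\omega$ and the endpoints of the special darts. Add a further site of $C$ if necessary, so that $|W|\ge3$. A site of $C$ outside $W$ belongs to only one child, and all its corners lie in long sides. Put
$$R_0=W\cup\bigcup_{A\in\Sigma}S_A .$$

The components left after removing $\Sigma$ partition $S_C\setminus R_0$ into **groups**. Sites of different groups are not neighbors in $V(S_C)$. Indeed, an edge between two sites outside $W$ lies on corners of one long side, or of two long sides that share a ladder.

For a group $P$, define the open set
$$O(P)=\Big\{x:\ \min_{p\in P}f_p(x)<\min_{r\in R_0}f_r(x)\Big\}.$$

**Lemma 8.** *The sets $O(P)$ are pairwise disjoint.*

*Proof.* Let $x\in O(P)$. Start at a site of $P$ that is nearer to $x$ than all of $R_0$. By Fact 3, we can move to strictly nearer neighbors until we reach a nearest site of $S_C$. This walk never enters $R_0$, so it stays in $P$. The nearest sites of $x$ are pairwise neighbors, so only one group can contain any of them. ∎

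### 5.2 Edge queries

Here *dead* means killed by a site of $S_C$. We first answer the query for $R_0$ and a few extra sites. We then identify $O(1)$ groups that can change the answer.

**Procedure Trace$(a,b,x)$.**

1. For each of $a,b$ that is a site of $C$, locate $x$ among the anchors of $C$ at that site, with $D=S$. Omit the anchor of $ab$, if there is one. If a killer is found, return it.
2. Let $R$ consist of $R_0$, $a$, $b$ and the sites of the flanking anchors.
3. Report that $R_0$ kills $x$, or return the $ab$-edge $e$ of $V(R)$ that contains $x$.

Step 3 combines one Edge query per child in $\Sigma$ with $O(K)$ primitive operations.

The next lemma says that no further site can cut $e$ only in its middle. This is where we need $C$ to be connected.

**Lemma 9.** *Every connected component of the dead points of $e$ contains an end of $e$.*

*Proof.* Otherwise some component is an open subarc $(u,v)$ whose ends are alive. Put $D=S_C\cup\{a,b\}$.

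Join $u$ to $v$ by an arc $\alpha$ through the interior of $\mathrm{cell}(a,D)$, and by an arc $\beta$ through the interior of $\mathrm{cell}(b,D)$. Then $\alpha$ and $[u,v]$ bound a disk $\Delta_a\subseteq\mathrm{cell}(a,R)$. Define $\Delta_b$ likewise. Their union $\Delta$ is a disk with boundary $\alpha\cup\beta$.

Call a site of $D\setminus\{a,b\}$ *inside* if its cell in $V(D)$ lies in $\Delta$. The interior of such a site's cell misses $\alpha\cup\beta$. So the site is inside as soon as its cell meets the interior of $\Delta$. In particular, a site nearest to a point of $(u,v)$ is inside. No site of $R$ is inside, because $\Delta\subseteq\mathrm{cell}(a,R)\cup\mathrm{cell}(b,R)$.

Follow a path in $C$ from an inside site to a site of $W$. It has an edge $qr$ with $q$ inside and $r$ not inside. The anchor $z$ of this edge lies only in the cells of $q$ and $r$. If $r\notin\{a,b\}$, then $z\notin\alpha\cup\beta$, so $z$ is interior to $\Delta$ and $r$ is inside. Hence we may assume $r=a$.

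Now $z\in\Delta\cap\mathrm{cell}(a,R)=\Delta_a$. Since $q\notin R$, the point $z$ is one of the marks in Step 1, but is not one of the marks $m,m'$ that flank $x$ at $a$.

The edge $e$ contains $x$ and avoids $m,m'$. So $u$ and $v$ also lie between $m$ and $m'$, and $m,m'\notin\Delta_a$. Thus $\alpha$ separates $z$ from $m,m'$ in $\mathrm{cell}(a,R)$. Consequently $u,v$ separate $z$ from $m,m'$ on $\partial\,\mathrm{cell}(a,D)$. By Fact 1, the mark $z$ lies between the consecutive marks $m$ and $m'$, a contradiction. ∎

Every point of $e$ is alive in $R_0$. So a point of $e$ killed by a site of a group $P$ lies in $O(P)$. By Lemma 8, a connected set of dead points of $e$ has all its killers in one group. Together with Lemma 9, this gives:

> **(∗)** A group that kills some point of $e$ kills an end of $e$.

**Lemma 10.** *Let $x\in J(a,b)$ be a named point alive in $R_0$. With $O(1)$ calls to Trace and $K^{O(1)}$ additional time, we can list $O(1)$ groups that contain all killers of $x$ in $S_C$.*

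*Proof.* All these killers lie in one group, so we may stop as soon as we find one. We use induction on the number of sites among $a,b$ that are outside $S_C$.

Suppose $a,b\in S_C$. Locate $x$ at $a$, with $D=S_C$, among the following marks: the anchors of $\hat C$ at $a$ other than that of $ab$, and the branch vertices on the cell of $a$. Their order is known from the stored skeleton.

If no killer is found, we obtain an arc $\pi$ of $\partial\,\mathrm{cell}(a,S_C)$ between two flanking marks. Its interior contains no branch vertex and at most one anchor. It therefore lies in at most two ladders, which we read from the skeleton. The sides of these ladders determine at most four children.

Let $R'$ consist of $a,b,\omega$, the sites of these children, and the sites of the flanking marks. By Fact 2, $\pi$ is also the arc of $\partial\,\mathrm{cell}(a,R')$ between those marks. If $x$ is alive in $R'$, it lies on $\pi$ and is alive in $S_C$. So a dead $x$ has a killer in one of these children. We list the groups of those children that are not in $\Sigma$.

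Now suppose $a\notin S_C$. Run Trace$(a,b,x)$. Unless it finds a killer, it returns an edge $e$. Each end $y$ of $e$ has a third site $c\in S_C$, and is a point of $J(c,b)$ alive in $R_0$. The pair $c,b$ has fewer sites outside $S_C$, so induction applies at both ends. By (∗), the two resulting lists suffice. The recursion has depth at most two. ∎

To answer Edge$_C(a,b,x)$, run Trace. If it does not show that $x$ is dead, apply Lemma 10 to both ends of the returned edge $e$. By (∗), the listed groups contain every site of $S_C$ that kills a point of $e$.

Query all children of these groups, and combine their answers with $e$. There are $O(1)$ groups, each with at most $K^{2/3}$ children. This proves Proposition 6. ∎

## 6. Proof of Theorem 1

**Going up.** Build the structures level by level. Let $Q_i$ bound the time of a query at level $i$. By Proposition 6, for a constant $c$,
$$Q_{i+1}\le cK_i^{2/3}Q_i+K_i^c .$$
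Hence $Q_i\le 2^{O(i+1)}B_i^{2/3}$. Building level $i+1$ takes $m_iK_i^{O(1)}Q_i$ time.

**Going down.** Apply Section 4 with $C=T$ and the clusters of level $i$ as parts. Keep the special darts of all higher levels special as well. Since the $m_i$ decrease geometrically, there are $O(m_i)$ special darts.

We compute the skeleton for $i=L,L-1,\dots,0$, with its paths contracted and with the corners of its branch vertices. A traversal of the skeleton gives its sides and runs. At level $L$ there are two special darts, and the skeleton is a path.

To pass from level $i+1$ to level $i$, treat each ladder separately. Let its sides be $X$ and $Y$. Its runs contain $O(K_i)$ newly special darts, which we find by scanning the children of $A(X)$ and $A(Y)$. The new branch vertices in the ladder are:

- the feet of the newly special darts;
- for two such darts in one twig, the vertex where their paths to the foot meet.

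The local form of Lemma 4 finds vertices of the first kind. A Median query, as in Lemma 5, finds each vertex of the second kind. Their corners determine how they are connected.

Each ladder therefore takes $K_i^{O(1)}Q_{i+1}$ time. At level $0$ every dart is special, so the skeleton is all of $G(T)$. Gluing its leaves in pairs gives $V(S)$.

**Total time.** By Lemma 3, the two phases take
$$\sum_{i<L}m_iK_i^{O(1)}Q_{i+1}\ \le\ n\sum_{i\ge0}2^{O(i+1)}B_i^{-1/3}\ \le\ n\sum_{i\ge0}2^{O(i+1)-i^2/6}\ =\ O(n).$$

**The variants.** If the cyclic orders are missing, sort the anchors at each site using (P3).

In a simple system, fix anchors conceptually without computing them. The anchor of $ab$ is alive in every set, so (P2) returns the unique $ab$-edge for it.

When using (P3), the algorithm never compares an anchor with another point interior to the same edge. Every point it locates is either a vertex or lies on an edge whose anchor is not among the marks. The cyclic order can therefore be read from the constant-size diagram of the sites involved. ∎

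## 7. Applications

### 7.1 Convex hulls: Theorem 2(e)

Let $S\subset\mathbb R^3$ be in convex position, with no four points coplanar. Put $f_p(u)=-\langle p,u\rangle$ on the unit sphere, and let $\omega$ be any point of $S$.

Then $V(R)$ is the normal fan of $\mathrm{conv}(R)$. Its cells are hemispheres, lunes or convex spherical polygons, and two cells share at most one edge. So this is a simple Voronoi system whose Delaunay graph is the edge graph of the hull. Theorem 1 applies without anchors. ∎

### 7.2 Abstract Voronoi diagrams

We use the model of [15]. Each pair of sites has a bisector, an unbounded simple curve that divides the plane into dominance regions $D(p,q)$ and $D(q,p)$. For every subset of sites, the Voronoi regions are nonempty and connected, and their closures cover the plane. Bisectors cross transversally in finitely many points. No three bisectors with a common site meet in a point.

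A large closed curve $\Gamma$ encloses all crossings and meets each bisector twice. We assume that the labelled arrangement of $\Gamma$ and $O(1)$ bisectors can be computed in constant time.

We use three known facts.

- At each point, dominance is a strict weak order on the sites [15].
- Inside $\Gamma$, the closed Voronoi regions are disks, and the vertices have degree three [15, 19].
- The farthest diagram is a tree, and all its faces are unbounded [20].

First we represent the orders by functions. For a nonempty proper subset $A$ of the sites, let $U_A$ be the open set where all sites of $A$ dominate all others. Put
$$f_p(x)=\sum_{A\not\ni p}\mathrm{dist}(x,\mathbb R^2\setminus U_A).$$
These functions are continuous, and $f_p(x)<f_q(x)$ exactly when $x\in D(p,q)$.

Next we add a frame. Close the disk bounded by $\Gamma$ to a sphere by attaching a collar $\Gamma\times[0,1]$ and a cap. On the collar put $f_p(\theta,t)=f_p(\theta)$. Extend continuously to the cap, with $|f_p|<M$ everywhere. Let $f_\omega$ equal $M$ on the disk, fall linearly to $-M$ across the collar, and equal $-M$ on the cap.

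Each $V(R)$ is now the abstract diagram truncated by $\Gamma$, with $\omega$ as its outer face. So this is a Voronoi system, and (P1)–(P3) take constant time.

**Proof of Theorem 2(a) and (b).** Let $H$ be a set of $k$ sites other than $\omega$, and put $U=S\setminus H$. Let $F$ be a face of the order-$k$ region
$$\{x:\max_{h\in H}f_h(x)\le\min_{q\in U}f_q(x)\}.$$
We must compute $V(U)\cap F$. Deletion is the case $k=1$. The face $F$ is a disk; it has no holes because every $D(q,h)$ is connected and unbounded.

Each edge of $\partial F$ has an *outer site*, its nearest site in $U$. Let $N$ consist of the outer sites and $\omega$.

If $\mathrm{cell}(q,U)$ meets $F$, it meets $\partial F$. This is because it is connected and contains the interior of $\mathrm{cell}(q,S)$, which is outside $F$. Hence $q\in N$, and
$$V(U)\cap F=V(N)\cap F.$$

Call a point of $\partial F$ a *transition* if the outer site changes there, say from $q$ to $q'$. It is a named point, interior to a $qq'$-edge of $V(N)$. The outer sites form a closed walk in the Delaunay graph of $N$. Choose a spanning tree of this walk, with transitions as anchors.

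If the walk misses $\omega$, fix a generic position on $\Gamma$ and find its nearest outer site by a linear scan. This gives an anchored edge to $\omega$.

We claim that the transitions involving $q$ occur around $\mathrm{cell}(q,N)$ in the reverse of their order around $F$. Consider
$$\Omega=\bigcup_{h\in H}\mathrm{int}\,\mathrm{cell}(q,N\cup\{h\}).$$
This open set is connected, since every term contains the interior of $\mathrm{cell}(q,S)$. It lies inside $\mathrm{cell}(q,N)$ and outside $F$. Each transition involving $q$ lies on the boundary of one of these disks. So any three such transitions are the tips of a tripod in $\Omega$, which proves the claim.

The claim gives the cyclic orders. The possible extra anchor is inserted by locating it. Theorem 1 now computes $V(N)$ in time linear in the size of $\partial F$.

Finally, walk around each cell from a transition that is an anchor. Merge the vertices of the cell with its sorted transitions, using (P3). Cut $V(N)$ at all transitions and keep the part inside $F$. This also takes linear time. ∎

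### 7.3 Farthest abstract diagrams: Theorem 2(c)

A farthest region can have many faces. We extend the diagram outside $\Gamma$ so that these faces join into one disk.

Keep only the $n$ sites that occur at infinity. Put $g_p=-f_p$ inside and on $\Gamma$, so that farthest becomes nearest. Fix a generic $\gamma\in\Gamma$, and number the sites so that
$$g_1(\gamma)<g_2(\gamma)<\dots<g_n(\gamma).$$
We never sort the sites; we only compare two of them at $\gamma$ when needed. The frame is site $1$.

Attach a cylinder $\Gamma\times[0,n]$ and raise the sites on it one at a time. Let $M$ exceed all differences $|g_p-g_q|$ on $\Gamma$. Put $\tau_q=n+1-q$ and
$$g_q(\theta,t)=g_q(\theta)+M\max(0,\,t-\tau_q).$$
At $t=n$, site $1$ is the unique nearest site. Close the cylinder with a cap on which this remains true.

We check that this is a Voronoi system. Fix $R\ni1$ and $q\in R\setminus\{1\}$. For $p<q$, the set $\{\theta:g_q(\theta)\le g_p(\theta)\}$ is an arc avoiding $\gamma$. The intersection $I_q$ of these arcs, over all $p<q$ in $R$, is therefore an arc. It has nonempty interior because $q$ has a farthest face.

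Site $q$ is never nearest above a point outside $I_q$: smaller sites do not move until $q$ has risen above site $1$. Above $\theta\in I_q$, it is nearest on an interval $[\lambda(\theta),\mu(\theta)]$. This interval starts when all larger sites have risen to its value, and ends when it reaches the best smaller site.

Here $\lambda<\tau_q\le\mu$, the function $\mu$ is continuous, and $\lambda$ is continuous except for finitely many jumps. So the part of the cell outside $\Gamma$ is a closed disk. The same holds for site $1$, whose part includes the cap.

This outer disk meets $\Gamma$ exactly in the arcs of the farthest faces of $q$. Those faces are disjoint disks, each meeting $\Gamma$ in one arc. Attaching them leaves a disk.

At any point of the cylinder, the nearest sites include at most two unmoved sites and at most one rising site. Triple ties occur only above bisector ends, at finitely many heights. The cells thus form a 3-regular plane graph, as required.

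The structure on the cylinder depends only on the numbering of the sites and the order of bisector ends on $\Gamma$. So (P1)–(P3) take constant time.

Consecutive faces at infinity give a closed walk through all sites, with anchors on $\Gamma$. The anchors of a site lie on the boundary of its outer disk. By Fact 1, their cyclic order is the reverse of their order on $\Gamma$. Apply Theorem 1 to a spanning tree of the walk, and extract the part inside $\Gamma$ as in Section 7.2. ∎

### 7.4 Farthest segments: Theorem 2(d)

The segments may cross or touch. We assume that no two overlap or share an endpoint, so that bisectors have empty interior. Crossing segments do not form an abstract Voronoi diagram, so we make each face at infinity a site of its own.

For a unit vector $u$, put $\eta_s(u)=\max_{y\in s}\langle y,u\rangle$. Then
$$d(x,s)=\max_{|u|=1}\big(\langle x,u\rangle-\eta_s(u)\big).$$
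The faces at infinity correspond to the arcs $\alpha$ of the unit circle on which one segment $s_\alpha$ minimizes $\eta_s$. This is the Gaussian map of [16]. Define
$$\varphi_\alpha(x)=\max_{u\in\alpha}\big(\langle x,u\rangle-\eta_{s_\alpha}(u)\big).$$
Exchanging maxima gives $\max_s d(x,s)=\max_\alpha\varphi_\alpha(x)$. Also $\varphi_\alpha(x)\le d(x,s_\alpha)$. So wherever $\varphi_\alpha$ is largest, $s_\alpha$ is a farthest segment.

Symbolically shorten the arcs so that they are disjoint. Then add independent, smaller infinitesimal constants to the $\varphi_\alpha$. The functions are semialgebraic, so counting dimensions shows that no four now tie, and that three tie at only finitely many points.

Consider the maximization diagram of any subset of these functions. Suppose $\varphi_\alpha$ is largest at $x$, with its value attained by $u\in\alpha$. Along the ray $x+tu$ it increases at rate $1$, while every other function increases at a smaller rate. So $\varphi_\alpha$ is strictly largest for all $t>0$. It is also strictly largest at all sufficiently distant points whose directions are close to $\alpha$.

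Thus each strict region is nonempty and connected, and each cell is the closure of its strict region. Moreover, every point of a cell is joined to infinity through that strict region. A cell therefore cannot have a hole or touch itself, since it would enclose a point of another region.

Inside a sufficiently large circle, the cells are consequently disks meeting at vertices of degree three. The collar construction of Section 7.2, with $f_\alpha=-\varphi_\alpha$, gives a Voronoi system. Its primitives are semialgebraic questions of constant size, involving constantly many infinitesimals. They take constant time on a real RAM.

In distant directions between two consecutive arcs, only those two arcs compete. Their cells therefore share an unbounded edge, on which we place an anchor. This gives a path through all arcs. Attach $\omega$ to the first arc, with an anchor in that arc's middle direction.

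The resulting spanning tree has bounded degree, so Theorem 1 computes the diagram in linear time. As the infinitesimals tend to zero, the functions converge locally uniformly. The limit cells cover the plane, and $s_\alpha$ is farthest throughout the limit cell of $\alpha$. Contracting edges of length zero gives the farthest-segment Voronoi diagram. ∎
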